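\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}

\title[Necksizes of surfaces with three Delaunay ends]
{Necksizes of Constant Mean Curvature Surfaces with Three Delaunay Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
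We determine, for every genus, which triples of necksizes occur on an
Alexandrov embedded constant mean curvature surface with three ends.
The spherical triangle inequalities, known for genus zero, hold in every
genus. In positive genus the necksizes fill an explicit smaller region,
which does not depend on the genus. In particular, a three-ended surface
with large necks has genus zero.
\end{abstract}

\maketitle

\section*{Introduction}

Each end of an Alexandrov embedded constant mean curvature (CMC) surface of
finite topology is asymptotic to a Delaunay unduloid, by the theorem of
Korevaar, Kusner and Solomon~\cite{KKS}. With the normalization $H=1$, an end
therefore has a necksize $n\in(0,\pi]$. A single end can have any necksize, and
Kilian, Rossman and Schmitt~\cite{KRS} showed how to produce Delaunay ends from
simple poles of a holomorphic potential. The global question is which ends can
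occur together on a complete surface.

For at most two ends the answer is known in every genus. There is no
surface with one end~\cite{Meeks}, and a surface with two ends is an
unduloid~\cite{KKS}. For three ends it is known in genus zero.
Gro{\ss}e-Brauckmann, Kusner and Sullivan~\cite{GKS1} classified these
\emph{triunduloids} and showed that their necksizes are exactly the solutions of
the spherical triangle inequalities
\begin{equation}\label{eq:spherical}
n_i\le n_j+n_l,\qquad n_1+n_2+n_3\le 2\pi .
\end{equation}
Here and below $\{i,j,l\}=\{1,2,3\}$. The same inequalities govern the loop
group construction of trinoids~\cite{SKKR}. They express that three rotations,
the monodromies about the ends, have product one.

In positive genus this product is only a product of commutators, which is no
restriction. Kapouleas~\cite{Kap} constructed three-ended surfaces of every
genus with very small necks, and some symmetric surfaces of genus one are
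analyzed in~\cite{GK}. The genus one surfaces with many cylindrical ends
described in~\cite{GKS0} violate the necksize bounds of genus zero~\cite{GKS2}.
To our knowledge, the only general restriction known for three ends and
positive genus has been the balancing of forces.

We find the exact range. Put $m_i=\frac12(n_j+n_l-n_i)$, and let $\calP$ be the
set of triples $(n_1,n_2,n_3)\in(0,\pi]^3$ for which $m_1,m_2,m_3$ are positive and
\begin{equation}\label{eq:P}
\sum_{i=1}^3\arccos\frac{2\pi-n_i}{\sqrt{(2\pi-m_j)(2\pi-m_l)}}<\frac{\pi}{2}.
\end{equation}
The main result, proved in Theorems~\ref{thm:main1} and~\ref{thm:main2}, is:

\begin{theorem*}
Let $g\ge1$. There is an Alexandrov embedded CMC surface of genus $g$ with three
ends of necksizes $n_1,n_2,n_3$ if and only if $(n_1,n_2,n_3)\in\calP$.
\end{theorem*}

Every triple in $\calP$ satisfies~\eqref{eq:spherical} strictly. So the spherical
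triangle inequalities hold in every genus, and handles make the range of
necksizes smaller. For three equal necksizes the range is
\[
n\le\tfrac{2}{3}\pi\quad\text{if } g=0,\qquad\qquad
n<\tfrac{4}{13}(5-2\sqrt3)\,\pi\approx0.4726\,\pi\quad\text{if } g\ge1 .
\]
Outside $\calP$, the classification in~\cite{GKS1} holds with no hypothesis on
the genus. For example, a three-ended surface with a cylindrical end is a
triunduloid.

The proof of necessity applies to the upper half $M^+$ of a surface with a
horizontal mirror plane. If $f$ is the immersion, $\nu$ the normal and $h$ the
height, then the form
\[
\beta=(\nu_3-2h)\,df+h\,d\nu
\]
is closed. Its horizontal part gives $M^+$ a flat metric. For an embedded surface
this metric is that of the polygon formed by the forces of the ends, with one
puncture for each handle. The same form $\beta$, rotated by the frame of
Lawson's conjugate cousin, integrates to an isometric immersion of the flat
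metric into a negatively curved ball. The ends are sent to arcs which subtend
their necksizes, and the punctures are sent to the boundary sphere. Distances in
the ball then keep the punctures out of an explicit lens about each side of the
polygon (Theorem~\ref{thm:lens}). This holds for any number of coplanar ends.
For three ends, an area inequality removes the assumption of embeddedness, and
$\calP$ is the set of triples for which the lenses fail to cover the triangle.

Some of the steps adapt known ideas. Lemma~\ref{lem:curvature} begins with
Serrin's height estimate~\cite{Serrin}, and it compares the curvature of a doubly
tangent sphere with the principal curvatures, as do Brendle~\cite{Brendle} and
Andrews and Li~\cite{AL}. The area inequality is modelled on the bound of Passare
and Rullg{\aa}rd for the area of an amoeba~\cite{PR}.

In Part~2 we realize every triple in $\calP$ in every positive genus by gluing
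triunduloids end to end. This method is due to Ratzkin~\cite{Ratzkin}, was
developed by Jleli and Pacard~\cite{JP}, and was suggested for higher genus
in~\cite{GKS1}. What is new there is a configuration of triunduloids which exists
on all of $\calP$. The resulting surfaces are Alexandrov embedded; we do not
decide which of them are embedded.

\section*{Unduloids, forces and mirror symmetry}

A \emph{CMC surface} is a proper immersion $f:M\to\R^3$ of a connected surface of
finite topology with mean curvature $1$. It is \emph{Alexandrov embedded} if its
ends are embedded and $f$ extends to a proper immersion of a three-manifold with
boundary $M$, into which the mean curvature vector points. Properly embedded
CMC surfaces belong to this class. We write $\nu$ for the outward normal and
$d\nu=df\circ A$. The tracefree operator $A^\circ=A-I$ has eigenvalues $\pm a$,
with $a\ge0$.

\subsection*{Unduloids}
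The \emph{necksize} $n\in(0,\pi]$ of an unduloid is the length of its shortest
parallel circle. The cylinder has $n=\pi$. The \emph{weight} is
\[
w(n)=n-\frac{n^2}{2\pi}.
\]
The function $w:[0,\pi]\to[0,\pi/2]$ is increasing and strictly concave. We
denote its inverse, which is strictly convex, by $N$. The radius $\rho(t)$ of an
unduloid, as a function of arclength on the axis, satisfies
$\rho(1+\rho'^2)^{-1/2}-\rho^2=w/2\pi$. Hence the principal curvature along the
parallel circles is $1+a$, and
\begin{equation}\label{eq:a}
a=\frac{w}{2\pi\rho^2}.
\end{equation}
The period is the perimeter of an ellipse with semiaxes $1/2$ and
$\sqrt{w/2\pi}$, so its derivative with respect to $w$ is positive.

\subsection*{Forces}
An end asymptotic to an unduloid of necksize $n_i$, going to infinity in the unit
direction $e_i$, has \emph{force} $F_i=w_ie_i$, where $w_i=w(n_i)$. We use the
following results, which are stated in this generality in~\cite{GKS1,GKS2}.

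\begin{known}[\cite{KKS,Meeks}]\label{thm:A}
Let $M$ be an Alexandrov embedded CMC surface with $k$ ends. Each end converges
exponentially, with all derivatives, to an unduloid, and $\sum F_i=0$.
Suppose that $M$ is \emph{coplanar}, that is, contained in a half-space; this
always holds if $k=3$. Then after a rigid motion $M$ is symmetric about the plane
$x_3=0$, this plane contains the axes of the ends, and $\nu_3$ has the same sign
as the height $h=f_3$.
\end{known}

\begin{known}[\cite{GKS1}]\label{thm:B}
There is a triunduloid with necksizes $n_1,n_2,n_3$ if and only
if~\eqref{eq:spherical} holds.
\end{known}

Let $M$ be coplanar with $k\ge3$. Its forces are not collinear, for otherwise $M$
would have a mirror plane parallel to every plane containing their direction, and
would be rotational. Let $J$ be the rotation of the horizontal plane $\R^2$ by
$\pi/2$. The \emph{force polygon} $\Pi$ is the convex polygon whose sides
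$\sigma_i$, run counterclockwise, are the vectors $JF_i$. So $\sigma_i$ has length
$w_i$ and outward normal $e_i$. If $M$ is embedded, we order parallel sides as the
ends are ordered at infinity.

\part{Necksize inequalities}

In Part~1 we show that the necksizes of a three-ended surface of positive genus
lie in $\calP$.

\section*{Outline of results}

Section~\ref{sec:lenses} is plane geometry. It defines the lenses and shows that
they cover the force triangle when the necksizes are not in $\calP$
(Lemma~\ref{lem:cover}).

Section~\ref{sec:flat} constructs the flat metric on the upper half of a coplanar
surface. For three ends its area is at most that of the force triangle
(Theorem~\ref{thm:area}). If equality holds, or if the surface is embedded, the
upper half is the punctured force polygon (Proposition~\ref{prop:chart}).

Section~\ref{sec:ball} immerses the flat metric in a ball
(Theorem~\ref{thm:immersion}). We deduce that the lenses contain no punctures
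(Theorem~\ref{thm:lens}), and that the area inequality is an equality if they cover
the triangle. Together these give Theorem~\ref{thm:main1}.

\section{Lenses}\label{sec:lenses}

\subsection{Angles}
We say that a plane triangle has necksizes $n_1,n_2,n_3$ if its sides have lengths
$w(n_1),w(n_2),w(n_3)$. Since $w$ is increasing and strictly concave, a
nondegenerate such triangle exists whenever $n_i\le n_j+n_l$ for all $i$. Put
\[
\vartheta(n)=\arccos(1-n/\pi).
\]
This function is increasing and concave on $[0,\pi]$, so $\vartheta(n)\ge n/2$.

\begin{lemma}\label{lem:angle}
\emph{(i)} In a triangle with necksizes $s,t,s+t$, the exterior angle $\chi(s,t)$
between the first two sides satisfies
\[
\cos\frac{\chi(s,t)}{2}=\frac{2\pi-s-t}{\sqrt{(2\pi-s)(2\pi-t)}} .
\]
\emph{(ii)} In a triangle with necksizes $s,t,n$, where $s,t\le n\le s+t$, every
exterior angle is greater than $\vartheta(n)$.
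\end{lemma}

\begin{proof}
By the law of cosines,
$4w(s)w(t)\cos^2(\chi/2)=w(s+t)^2-(w(s)-w(t))^2$. Since
$w(s)-w(t)=(s-t)(2\pi-s-t)/2\pi$, this gives (i).

In (ii) the smallest exterior angle is opposite the longest side. The angles
adjacent to that side are acute, so shortening the other two sides decreases this
exterior angle. We may therefore assume $s+t=n$. Then
$(2\pi-s)(2\pi-t)>2\pi(2\pi-n)$, and (i) gives
$\cos^2(\chi/2)<1-n/2\pi=\cos^2(\vartheta(n)/2)$.
\end{proof}

Since $n_i=m_j+m_l$, condition~\eqref{eq:P} says that
\begin{equation}\label{eq:chi}
\chi_1+\chi_2+\chi_3<\pi,\qquad\text{where }\chi_i=\chi(m_j,m_l).
\end{equation}
As $\chi_i>\vartheta(n_i)\ge n_i/2$, every triple in $\calP$
satisfies~\eqref{eq:spherical} strictly. In particular its entries are less than
$\pi$.

\subsection{Covering the force triangle}

\begin{definition}
The \emph{lens} of a segment $[p,p']$ of length $w(n)$ is the set of $y\in\R^2$
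within distance $\pi/2$ of both $p$ and $p'$ such that
\[
N(|y-p|)+N(|y-p'|)\le n .
\]
It is compact and convex, and it contains the segment. We write $L_i$ for the
lens of $\sigma_i$.
\end{definition}

\begin{lemma}\label{lem:cover}
Let $\Pi$ be a nondegenerate triangle whose triple of necksizes is not in $\calP$.
Then either $\Pi\subset L_i$ for some $i$, or $L_1\cap L_2\cap L_3$ contains an
interior point of $\Pi$. In both cases the lenses cover $\Pi$.
\end{lemma}

\begin{proof}
Let $p_i$ be the vertex opposite $\sigma_i$. If $n_i\ge n_j+n_l$, then
$p_i\in L_i$ and so $\Pi\subset L_i$. Otherwise all $m_i$ are positive and
$\sum\chi_i\ge\pi$. Put $r_i=w(m_i)$, and let $q$ minimize
$\max_i|q-p_i|/r_i$, with minimum $\lambda>0$. Then $q$ lies in the convex hull of
those $p_i$ for which $|q-p_i|=\lambda r_i$.

If $q\in\sigma_i$, then $\lambda=w_i/(r_j+r_l)<1$. If $q$ is an interior point, then
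$|q-p_i|=\lambda r_i$ for all $i$, and the triangle $qp_jp_l$ is similar to one
with sides $r_j,r_l,w_i/\lambda$. Were $\lambda>1$, its angle at $q$ would be less
than $\pi-\chi_i$, and the three angles at $q$ would sum to less than $2\pi$.
So $\lambda\le1$.

In either case some interior point $y$ satisfies $|y-p_i|\le r_i$ for all $i$.
Since $m_j+m_l=n_i$, this point lies in each lens. The last statement follows by
convexity.
\end{proof}

\section{The flat metric on the upper half}\label{sec:flat}

For the rest of Part~1, $M$ is a coplanar Alexandrov embedded CMC surface of
genus $g$ with $k\ge3$ ends, placed as in Theorem~\ref{thm:A}. Its upper half
$M^+=\{h>0\}$ is connected and has Euler characteristic $1-g$. We orient $M^+$ by
vertical projection, and put $\kk=(0,0,1)$ and
\[
\psi=\nu_3-h .
\]

\subsection{A curvature estimate}
The sphere tangent to $M$ at a point and at its mirror image has radius
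$h/\nu_3$. The next lemma says that it is more curved than $M$ in every
direction.

\begin{lemma}\label{lem:curvature}
The function $\mu=\psi/h$ is smooth and positive on $M$, and $\mu>a$ on $M^+$.
\end{lemma}

\begin{proof}
On $\partial M^+$ we have $\psi=h=0$ and $\nabla h=\kk$, so $\mu$ is smooth. On an
unduloid with axis in the mirror plane, $\nu_3/h$ is the principal curvature along
the parallel circles, so $\mu=a$ there. Hence $a/\mu\to1$ along the ends of $M$.
We have the standard identities
\begin{gather*}
\Delta h=-2\nu_3,\qquad \Delta\psi=-2a^2\nu_3,\qquad \nabla\psi=A^\circ\nabla h,\\
|\nabla h|^2=1-\nu_3^2,\qquad \Delta\log a=2(1-a^2),
\end{gather*}
the last away from the umbilics, which are isolated.

Thus $\psi$ is superharmonic on $M^+$, zero on the boundary, and positive far out
on the ends. So $\psi>0$ on $M^+$, and $\mu>0$ on $\partial M^+$ by the Hopf lemma.
Along $\partial M^+$ the direction $\kk$ is principal and
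$\mu=\ip{A^\circ\kk}{\kk}$. Hence $\mu=a$ there.

Let $u=\log(a/\mu)$ and $Q=1-h^2-\psi^2$. On $M^+$ we have
$Q=1-\nu_3^2+2h\psi>0$. Using $\nu_3=h+\psi$, we find
\[
\Delta\log h=-2-\frac{Q}{h^2},\qquad
\Delta\log\psi=-2a^2-\frac{a^2Q}{\psi^2},
\]
and therefore
\[
\Delta u=\frac{Q}{h^2}\,(e^{2u}-1).
\]
The function $u$ tends to $0$ at $\partial M^+$ and at infinity, and to $-\infty$ at
umbilics. It has no positive interior maximum, so $u\le0$. By the strong maximum
principle, either $u<0$ on $M^+$ or $u\equiv0$. In the second case $M$ has no
umbilics. A principal line field would then be nonsingular and asymptotic to the
parallel circles on each end. This is impossible by the Poincar\'e--Hopf theorem,
as $M$ has negative Euler characteristic.
\end{proof}

\subsection{The force form}
By Lemma~\ref{lem:curvature}, the operator $B=\psi I+hA^\circ$ is positive definite
on $M^+$. Define
\[
\beta=df\circ B=(\nu_3-2h)\,df+h\,d\nu,\qquad \alpha=2(\beta_1,\beta_2).
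\]
These forms vanish on $\partial M^+$. They are closed, because
$d\psi=dh\circ A^\circ$ gives
\[
d\beta=(dh\circ A^\circ)\wedge df+dh\wedge(df\circ A^\circ)
=(\tr A^\circ)\,dh\wedge df=0 .
\]
The same identity gives $\beta_3=d(h\psi)$. Since $B>0$ and $\nu_3>0$, the local
primitives of $\alpha$ are orientation preserving charts on $M^+$. They differ by
translations, and they define the flat metric $|\alpha|^2$.

Write the upper half of the $i$th end as a normal graph over its asymptote. It
then has coordinates $(t,\theta)\in[0,\infty)\times(0,\pi)$, where $\theta$ is the
angle about the axis. We attach the arc $S_i=\{\infty\}\times(0,\pi)$ and put
\[
X=M^+\cup S_1\cup\dots\cup S_k .
\]

\begin{lemma}\label{lem:X}
\emph{(i)} A primitive of $\alpha$ on the $i$th end extends continuously to
$t=\infty$, and maps $S_i$ homeomorphically onto a translate of the open side
$\sigma_i$. Near each point of $S_i$ it is a chart into a half-plane with outward
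normal $e_i$.

\emph{(ii)} The function $h\psi$ extends to a positive continuous function on $X$,
and the sets $\{h\psi\ge\varepsilon\}$ are compact for $\varepsilon>0$.
\end{lemma}

\begin{proof}
Take $e_i=(1,0)$, and write the asymptote as $(t,-\rho\cos\theta,\rho\sin\theta)$.
On it $\psi=ha$, so $B$ is zero along the meridians and $2ha$ along the circles.
By~\eqref{eq:a}, on the end of $M$ we have, for some $\gamma>0$,
\[
\alpha=\Bigl(0,\ \frac{2w_i}{\pi}\sin^2\theta\,d\theta\Bigr)+O(e^{-\gamma t}),
\qquad h\psi=\frac{w_i}{2\pi}\sin^2\theta+O(e^{-\gamma t}).
\]
So a suitable primitive $\Phi=(\Phi_1,\Phi_2)$ converges uniformly to
$(0,w_i(\theta-\sin\theta\cos\theta)/\pi)$ as $t\to\infty$. Near a point of $S_i$,
the functions $(t,\Phi_2)$ are positively oriented coordinates. In these
coordinates $\partial_t\Phi_1>0$, since $\Phi$ preserves orientation. Hence
$\Phi_1$ increases to $0$ along each level curve of $\Phi_2$, which proves (i).

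Adding to $X$ the boundary $\partial M^+$ and the endpoints of the $S_i$ gives a
compact space. On it $h\psi$ is continuous, and vanishes exactly at the added
points. This proves (ii).
\end{proof}

Thus $X$ is a flat surface with straight boundary. We write
$\area X=\int_{M^+}\alpha_1\wedge\alpha_2$.

\subsection{The area inequality}
If $M$ is not embedded, then $X$ may have handles and $\alpha$ may have periods. We
compare $X$ with $\Pi$ by means of a convex function on the mirror plane.

\begin{theorem}\label{thm:area}
Let $k=3$. Then $\area X\le\area\Pi$. If equality holds, then $\alpha$ has an
injective primitive $\Phi:M^+\to\Pi$.
\end{theorem}

\begin{proof}
\textit{Step 1.}
Let $r=h/\nu_3=1/(1+\mu)$ and $c=f-r\nu$. Then $c$ is a smooth proper map from $M$
to the mirror plane $\R^2$, at distance less than $1$ from $f$. The tangential part
of $dc$ is $df\circ(I-rA)$, and $\nu_3(I-rA)=\psi I-hA^\circ$. Since $dc$ is
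horizontal, tangent vectors $v,v'$ of $M^+$ satisfy
\[
\ip{\alpha(v)}{dc(v')}=2\ip{Bv}{(I-rA)v'}=\frac{2\det B}{\nu_3}\,\ip{v}{v'} .
\]
Hence $c$ is a local diffeomorphism on $M^+$, and $\alpha=W\,dc$ with $W$ a
symmetric positive definite matrix. In particular $c$ preserves orientation.

\textit{Step 2.}
For $y\in\R^2$ let $\overline W(y)$ be the sum of $W(x)$ over all $x\in M^+$ with
$c(x)=y$. The entries of $W\,dc_1\wedge dc_2$ are $\alpha_b\wedge dc_2$ and
$dc_1\wedge\alpha_b$ for $b=1,2$. These are smooth up to $\partial M^+$, so
$\overline W$ is locally integrable. For every test function $\varphi$,
\[
\int_{\R^2}\bigl(\overline W_{b1}\,\partial_2\varphi-\overline W_{b2}\,\partial_1\varphi\bigr)
=\int_{M^+}\alpha_b\wedge d(\varphi\circ c)=0,
\]
because $\alpha$ is closed and vanishes on $\partial M^+$. So the rows of
$\overline W$ are gradients. Being symmetric and nonnegative, $\overline W$ is the
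distributional Hessian of a convex function $E$ on $\R^2$.

\textit{Step 3.}
Outside a compact set, $\overline W$ is supported in three disjoint half-strips
with directions $e_i$. So $\nabla E$ is constant in each of the three sectors
between them. Take $e_i=(1,0)$, and let $\xi$ be a bump function on $\R$ with
integral one, supported far to the right. The jump of $\nabla E$ across the $i$th
strip is
\[
\int_{\text{strip}}\xi(y_1)\,\overline WJe_i\,dy
=\int_{\text{end}}\xi(c_1)\,dc_1\wedge\alpha=JF_i,
\]
by Stokes' theorem and Lemma~\ref{lem:X}. After adding a linear function to $E$,
the three constants are the vertices of $\Pi$.

Let $p$ be a subgradient of $E$ at some point, and let $v\ne e_1,e_2,e_3$ be a unit
vector. The ray from that point in direction $v$ ends in one of the sectors. By
convexity $\ip{p}{v}\le\max_\Pi\ip{\cdot}{v}$. Hence all subgradients of $E$ lie in
$\Pi$.

\textit{Step 4.}
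The function $\det\overline W$ is the density of the absolutely continuous part of
the Monge--Amp\`ere measure of $E$. The determinant is strictly superadditive on
positive definite $2\times2$ matrices. Therefore
\[
\area X=\int_{\R^2}\sum_{c(x)=y}\det W(x)\,dy\le\int_{\R^2}\det\overline W\le\area\Pi .
\]
If equality holds, the open set of points with two or more preimages has measure
zero, so $c$ is injective on $M^+$. Then $\Phi=\nabla E\circ c$ is a primitive of
$\alpha$ with values in $\Pi$. It is injective because $E$ is convex and has
positive definite Hessian on $c(M^+)$.
\end{proof}

\begin{proposition}\label{prop:chart}
Suppose that $M$ is embedded, or that $k=3$ and $\area X=\area\Pi$. Then a
primitive of $\alpha$ maps $X$ homeomorphically onto $\Pi$ with its vertices and
$g$ interior points removed. It maps $S_i$ onto the open side $\sigma_i$.
\end{proposition}

\begin{proof}
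We first find an injective primitive $\Phi:M^+\to\Pi$ with $\Phi(S_i)\subset\sigma_i$.
In the second case Theorem~\ref{thm:area} provides it, since a triangle contains
only one translate of each of its sides.

If $M$ is embedded, then $M^+$ is a graph over a plane domain. Its homology is
generated by the compact boundary curves, so $\alpha=d\Phi$. The noncompact
boundary curves join consecutive ends, and $\Phi$ is constant on each boundary
curve. After a translation, the arcs $\Phi(S_i)$ therefore run once around
$\partial\Pi$. Away from $\partial\Pi$ and finitely many points, the number of
preimages of a point is its winding number with respect to $\partial\Pi$. As $\Phi$
is open on $M^+$, it is injective there and has values in $\Pi$.

In both cases $\Phi(M^+)$ is open, and its frontier lies in the union of
$\partial\Pi$ and the finite set $\Phi(\partial M^+)$. So $\Phi(M^+)$ is the interior
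of $\Pi$ minus a finite set. The Euler characteristic shows that this set has $g$
elements.
\end{proof}

We call these $g$ points the \emph{punctures}.

\section{The isometric immersion into a ball}\label{sec:ball}

\subsection{A metric on the ball}
On the closed unit ball $\Ball\subset\R^3$, with polar coordinates
$Z=\varrho\,\omega$, consider
\[
G=|dZ|^2-\ip{Z}{dZ}^2=(1-\varrho^2)\,d\varrho^2+\varrho^2|d\omega|^2 .
\]
In the interior, $G$ is a Riemannian metric. Its sectional curvatures lie between
$-(1-\varrho^2)^{-2}$ and $-(1-\varrho^2)^{-1}$, so they are negative. The path
distance $d_G$ induces the usual topology on $\Ball$, and paths through the center
show that $d_G\le\pi/2$. Distances between boundary points are related to angles
as weights are to necksizes.

\begin{lemma}\label{lem:distance}
If $Z,Z'\in\partial\Ball$ make an angle $n\in[0,\pi]$, then $d_G(Z,Z')\ge w(n)$.
\end{lemma}

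\begin{proof}
Let $s$ be the minimum of $\varrho$ on a path from $Z$ to $Z'$. By the
Cauchy--Schwarz inequality, its length element is at least
\[
s\,|d\omega|+\sqrt{1-s^2/\varrho^2}\,\sqrt{1-\varrho^2}\,|d\varrho|,
\]
where the first term is omitted if $s=0$. So its length is at least
\begin{align*}
sn+2\int_s^1\sqrt{(1-\varrho^2)(\varrho^2-s^2)}\,\frac{d\varrho}{\varrho}
&=sn+\frac{\pi}{2}(1-s)^2\\
&=w(n)+\frac{\pi}{2}\Bigl(1-s-\frac{n}{\pi}\Bigr)^2 .\qedhere
\end{align*}
\end{proof}

\subsection{The cousin frame}
On $\R^3$-valued functions on $M$, define the connection
\[
Dv=dv+\eta\times v,\qquad \eta=-2\,\nu\times df .
\]
On an orthonormal tangent pair $v_1,v_2$ with cross product $\nu$ we have
$d\eta(v_1,v_2)=-2(\tr A)\nu=-4\nu$ and $\eta(v_1)\times\eta(v_2)=4\nu$. So $D$ is
flat, and on the universal cover there is a map $R$ into $\mathrm{SO}(3)$ with
$d(Rv)=R\,Dv$ for all $v$. It is the image in $\mathrm{SO}(3)$ of Lawson's conjugate
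cousin~\cite{Lawson,GKS1}. We define
\[
Z=R\,(\kk-2h\nu).
\]

\begin{theorem}\label{thm:immersion}
The map $Z$ is an isometric immersion of the universal cover of
$(M^+,|\alpha|^2)$ into the interior of $(\Ball,G)$, and
\begin{equation}\label{eq:norm}
|Z|^2=1-4h\psi .
\end{equation}
It extends continuously to the universal cover of $X$. Its limits at the two
endpoints of a lift of $S_i$ are unit vectors which make the angle $n_i$.
\end{theorem}

\begin{proof}
Equation~\eqref{eq:norm} is immediate. We have $D\kk=2\nu\,dh-2\nu_3\,df$ and
$D\nu=d\nu-2\,df$. Hence
\[
D(\kk-2h\nu)=-2\nu_3\,df-2h\,d\nu+4h\,df=-2\beta,
\]
so $dZ=-2R\beta$. By~\eqref{eq:norm}, $\ip{Z}{dZ}=-2\,d(h\psi)=-2\beta_3$. Therefore
\[
Z^*G=4|\beta|^2-4\beta_3^2=|\alpha|^2 .
\]

On an end, $|\partial_tZ|=2|\beta(\partial_t)|$ decays exponentially, so $Z$ converges
uniformly as $t\to\infty$. On each of the two boundary curves of the end, $Z=R\kk$
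is constant. Along the upper half of a neck circle of the asymptote, $\eta$ is
parallel to $e_i$ and integrates to $\pm n_ie_i$. So parallel transport along this
arc is a rotation through $n_i$ about a horizontal axis. Arcs on $M$ joining the
two boundary curves converge to such half circles. Hence the two constant values
of $Z$ make the angle $n_i$.
\end{proof}

Call a continuous map $\iota$ from a subset of $\R^2$ to $X$ a \emph{local
translation} if it is a translation in the charts of $X$. Let $K$ be a convex set
which meets the open side $\sigma_i=(p,p')$, and let $\iota$ be a local translation on
$K\cup(p,p')$ which identifies $(p,p')$ with $S_i$. After lifting $\iota$ we obtain a
map $\zeta=Z\circ\iota$. It is $1$-Lipschitz for $d_G$ on $K$ and on $(p,p')$, and so
extends to their closures. By Theorem~\ref{thm:immersion}, the triangle inequality
on the sphere and Lemma~\ref{lem:distance}, every $Z'\in\partial\Ball$ satisfies
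\begin{equation}\label{eq:key}
\begin{split}
n_i&\le\angle(\zeta(p),Z')+\angle(\zeta(p'),Z')\\
&\le N\bigl(d_G(\zeta(p),Z')\bigr)+N\bigl(d_G(\zeta(p'),Z')\bigr).
\end{split}
\end{equation}

\subsection{Lenses contain no punctures}

\begin{theorem}\label{thm:lens}
Suppose that $M$ is embedded, or that $k=3$ and $\area X=\area\Pi$. Then no
puncture lies in any of the lenses $L_i$. In particular, if the lenses cover $\Pi$,
then $M$ has genus zero.
\end{theorem}

\begin{proof}
Identify $X$ with a subset of $\Pi$ by Proposition~\ref{prop:chart}. Suppose that
$L_i$ contains punctures, and let $y$ be one nearest to the line through
$\sigma_i=[p,p']$. The triangle $pp'y$ lies in $L_i$, so apart from its vertices it
lies in $X$. We obtain a $1$-Lipschitz map $\zeta$ on the closed triangle. By
Lemma~\ref{lem:X}(ii) and~\eqref{eq:norm}, $\zeta(y)\in\partial\Ball$.
Now~\eqref{eq:key} gives
\begin{align*}
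n_i&\le N\bigl(d_G(\zeta(p),\zeta(y))\bigr)+N\bigl(d_G(\zeta(p'),\zeta(y))\bigr)\\
&\le N(|y-p|)+N(|y-p'|)\le n_i .
\end{align*}
So $d_G(\zeta(p),\zeta(y))=|y-p|$. The open segment $(p,y)$ lies in $M^+$, and its
image is therefore a geodesic of $G$. The second fundamental form of the immersion
$Z$ vanishes in the direction of this segment, so its determinant is not positive
there. Since $G$ is negatively curved, the Gauss equation shows that $|\alpha|^2$
has negative curvature along the segment. But this metric is flat.
\end{proof}

\begin{corollary}
An embedded coplanar CMC surface with $k\ge3$ ends, all of them cylindrical, has
at least five ends.
\end{corollary}

\begin{proof}
If $k\le4$, each interior point of $\Pi$ sees some side under an angle of at least
$\pi/2$. Since $\vartheta(\pi)=\pi/2$, Lemma~\ref{lem:angle}(ii) places the point in
the lens of that side. So $g=0$. But in genus zero at most $k-2$ ends are
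cylindrical~\cite{GKS2}.
\end{proof}

\subsection{Surfaces with three ends}
It remains to treat three-ended surfaces with $\area X<\area\Pi$. The next lemma
constructs triangles in $X$ with no assumption on its topology.

\begin{lemma}\label{lem:triangle}
Let $k=3$, let $q\in L_i$ be an interior point of $\Pi$, and let $\Delta$ be the
triangle with base $\sigma_i$ and apex $q$. Then the identification of the open
base with $S_i$ extends to a local translation which maps the interior of
$\Delta$ into $M^+$.
\end{lemma}

\begin{proof}
Write $\sigma_i=[p,p']$ and take its midpoint as the origin. Consider the set of
$s\in(0,1)$ for which the identification extends to a local translation $\iota$ on
the closed triangle $s\Delta$, with $\iota(s\Delta\setminus\sigma_i)\subset M^+$. Such an
extension is unique. By Lemma~\ref{lem:X}(i) and the compactness of $s\Delta$, this
set is a nonempty interval $(0,s_0)$. Suppose that $s_0<1$.

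Let $s<s_0$ and $y\in\Delta$. The path from $p$ to $sp$ to $sy$ shows that
\[
d_G(\zeta(p),\zeta(sy))\le(1-s)\,w_i/2+s\,|y-p|,
\]
and likewise for $p'$. Since $N$ is strictly convex and $y\in L_i$,
\[
N\bigl(d_G(\zeta(p),\zeta(sy))\bigr)+N\bigl(d_G(\zeta(p'),\zeta(sy))\bigr)
\le2(1-s_0)N(w_i/2)+s_0n_i<n_i .
\]
By~\eqref{eq:key}, the points $\zeta(sy)$ stay in a compact subset of the open
ball. By~\eqref{eq:norm} and Lemma~\ref{lem:X}(ii), the points $\iota(sy)$ stay in a
compact subset of $X$. Hence $\iota$ extends to a local translation on $s_0\Delta$.

Suppose that $\iota(y)$ lies on an arc $S_b$ for some $y\in s_0\Delta$. By
Lemma~\ref{lem:X}(i), $y$ is a local maximum of $\ip{\cdot}{e_b}$ on $s_0\Delta$, and
so a global one. As $q$ is interior to $\Pi$, each of the three functions
$\ip{\cdot}{e_b}$ attains its maximum over $\Delta$ only on the base. So $y\in\sigma_i$.
Thus $s_0$ belongs to our set, a contradiction.
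\end{proof}

\begin{theorem}\label{thm:main1}
Let $M$ be an Alexandrov embedded CMC surface with three ends. Then its necksizes
satisfy the spherical triangle inequalities~\eqref{eq:spherical}. If $M$ has
positive genus, they lie in $\calP$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:B} and the remark after~\eqref{eq:chi}, it suffices to show
that $g=0$ if the necksizes are not in $\calP$. In that case the lenses cover $\Pi$
by Lemma~\ref{lem:cover}. By Theorems~\ref{thm:area} and~\ref{thm:lens}, we need
only show that $\area X\ge\area\Pi$.

Consider a triangle $\Delta$ and a map $\iota$ as in Lemma~\ref{lem:triangle}, and let
$p$ be either endpoint of $\sigma_i$. From an interior point $y$ of $\Delta$, the ray in
direction $p-q$ stays in the interior until it meets the open base. So the straight
line in $X$ from $\iota(y)$ in this direction first meets the boundary of $X$ on
$S_i$. Its length and endpoint determine $y$. Hence $\iota$ is injective on the
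interior of $\Delta$.

If $\Pi\subset L_i$, we let $q$ tend to the vertex opposite $\sigma_i$, and obtain
$\area X\ge\area\Pi$. Otherwise, by Lemma~\ref{lem:cover}, we may use the same point
$q$ for all three sides. The images of the three open triangles are then disjoint.
Indeed, let $p$ be the common vertex of $\sigma_i$ and $\sigma_j$. In direction $p-q$,
the lines from the $i$th image end on $S_i$, and those from the $j$th image end on
$S_j$. The three triangles have total area $\area\Pi$, which completes the proof.
\end{proof}

\part{Existence in every positive genus}

In Part~2 we show that every triple in $\calP$ occurs in every genus $g\ge1$.

\section*{Outline of results}

Call a triangle \emph{admissible} if it has necksizes which
satisfy~\eqref{eq:spherical} strictly. In Section~\ref{sec:networks} we divide a
triangle with necksizes in $\calP$ into three admissible triangles, one of which
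again has necksizes in $\calP$ (Lemma~\ref{lem:subdivide}). Repeating this gives
balanced networks with any number of cycles (Proposition~\ref{prop:network}).

In Section~\ref{sec:gluing} we place a triunduloid at each vertex of a large copy
of such a network, and join their ends along its edges
(Theorem~\ref{thm:gluing}). The main theorem follows (Theorem~\ref{thm:main2}).

\section{Networks}\label{sec:networks}

\subsection{Subdividing the force triangle}

\begin{lemma}\label{lem:subdivide}
Let $\Pi$ be a triangle with necksizes in $\calP$. There is an interior point $q$
such that the three triangles $\Delta_i$ with base $\sigma_i$ and apex $q$ are
admissible, and one of them has necksizes in $\calP$.
\end{lemma}

\begin{proof}
\textit{Step 1.}
Let $n_3$ be the largest necksize. For $0\le s\le\pi-n_3$ put $\ell_i=m_i+s$, so that
$0<\ell_i<\pi$. Let $\chi_i(s)$ be the exterior angle between the first two sides of
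a triangle $\Delta_i$ with necksizes $\ell_j,\ell_l,n_i$. Lemma~\ref{lem:angle}(ii)
gives
\begin{equation}\label{eq:exterior}
\chi_i(s)>\max\{\vartheta(\ell_j),\,\vartheta(\ell_l),\,\vartheta(n_i)\}.
\end{equation}
By~\eqref{eq:chi}, $\sum\chi_i(0)<\pi$. At $s=\pi-n_3$,
\[
\sum\chi_i(s)>\vartheta(\ell_2)+\vartheta(\ell_1)+\vartheta(n_3)
\ge\tfrac12(\ell_1+\ell_2+n_3)=\pi .
\]
So $\sum\chi_i(s)=\pi$ for some $s\in(0,\pi-n_3)$. For this $s$ the apex angles sum
to $2\pi$, and the three triangles fit around a point $q$ to form $\Pi$. They are
admissible, because $|\ell_j-\ell_l|<n_i<\ell_j+\ell_l$ and
$\ell_j+\ell_l+n_i=2n_i+2s<2\pi$.

\textit{Step 2.}
By~\eqref{eq:exterior}, $\sum\vartheta(\ell_i)<\pi$. So for some $i$ the apex angle of
$\Delta_i$ exceeds $\vartheta(\ell_j)+\vartheta(\ell_l)$. Choose a ray from $q$ into
$\Delta_i$ which makes angles $\phi_j>\vartheta(\ell_j)$ and $\phi_l>\vartheta(\ell_l)$ with
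the sides $[q,p_j]$ and $[q,p_l]$. We have $N'(0)=1$ and
$N'(w(\ell))=1/\cos\vartheta(\ell)$. Hence the point $y$ at a small distance
$\varepsilon$ along the ray satisfies
\[
N(|y-q|)+N(|y-p_j|)
=\ell_j+\varepsilon\Bigl(1-\frac{\cos\phi_j}{\cos\vartheta(\ell_j)}\Bigr)+o(\varepsilon)>\ell_j .
\]
So $y$ is outside the lens of $[q,p_j]$, and likewise outside that of $[q,p_l]$. It is
outside $L_i$ because $q$ is. Thus $\Delta_i$ is not covered by its lenses, and by
Lemma~\ref{lem:cover} its necksizes lie in $\calP$.
\end{proof}

\subsection{Networks of every genus}

\begin{definition}
A \emph{network} is a finite connected graph with edges and rays, in which every
vertex has valence three, together with a point $x_v\in\R^3$ for each vertex $v$ and
a force $F_{ve}\in\R^3$ for each edge or ray $e$ at $v$. We require:
\begin{enumerate}
\item The three forces at a vertex sum to zero and are the sides of an admissible
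triangle.
\item If $e$ joins $v$ to $v'$, then $F_{v'e}=-F_{ve}$, and $x_{v'}-x_v$ is a positive
multiple of $F_{ve}$.
\end{enumerate}
The \emph{genus} of the network is the first Betti number of the graph.
\end{definition}

\begin{proposition}\label{prop:network}
For each triple in $\calP$ and each $g\ge1$ there is a network of genus $g$ with
three rays, whose forces have lengths $w(n_1),w(n_2),w(n_3)$.
\end{proposition}

\begin{proof}
We work in a plane and start from a single vertex with three rays. Suppose that a
network has a vertex, placed at the origin, whose force triangle $\Pi$ has necksizes
in $\calP$. Take $q$ and $\Delta_i$ from Lemma~\ref{lem:subdivide}, and let $d_i$ be the
distance from $q$ to the line through $\sigma_i$.

Replace the vertex by three mutually adjacent vertices at the points
$x_i=\varepsilon e_i/d_i$. For small $\varepsilon>0$ these lie on the old edges or rays.
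As forces at $x_i$ take the outward normals of the sides of $\Delta_i$, multiplied by
the lengths of the sides. Then (1) holds. The function
$y\mapsto\ip{x_j-x_i}{y-q}$ vanishes on the common side of $\Delta_i$ and $\Delta_j$ and is
negative inside $\Delta_i$. So (2) holds.

The genus has increased by one and the forces of the rays are unchanged. One of
the new vertices has necksizes in $\calP$, so the step can be repeated.
\end{proof}

\section{Gluing triunduloids}\label{sec:gluing}

\subsection{The building blocks}
A noncylindrical unduloid with oriented axis is determined by its force $F$ and
the center $z$ of one of its necks. Let $\tau(F)$ be its period vector in the
direction of $F$. The derivative $d\tau$ is symmetric and positive definite, because
the period has positive derivative with respect to $|F|$. The normal components
of the variations $(\dot F,\dot z)$ are the \emph{geometric Jacobi fields} of the
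unduloid. They solve $\calL u=0$, where $\calL=\Delta+|A|^2$, and they grow at most
linearly.

We use two known facts about a triunduloid $T$ with admissible force triangle. Both
rest on the theorem of~\cite{GKKRS} that $T$ has no nonzero $L^2$ Jacobi field. For
the linear theory see~\cite{KMP,MPP,JP}. We write $t$ for distance along the axis
of an end, and $\gamma>0$ for a sufficiently small rate of decay.

\begin{itemize}
\item[(F1)]
$T$ lies in a smooth family of triunduloids parametrized by a translation
$x\in\R^3$ and by the nearby balanced triples of forces. (The necksizes are local
coordinates on the moduli space by~\cite{GKS1} and the Diffeomorphism Theorem
of~\cite{GKKRS}.) The asymptotes vary smoothly in the family. On each end, the
Jacobi field of a variation in the family is the geometric Jacobi field of the
varying asymptote plus $O(e^{-\gamma t})$.

\item[(F2)]
Fix a rate $\delta_e\in(0,\gamma)$ for each end $e$, and use H\"older norms with weight
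$e^{\delta_et}$ on that end. For $\varphi$ with finite $C^{0,1/2}$ norm, the equation
$\calL u=\varphi$ has a solution, linear in $\varphi$, of the form $u=Y_e+r_e$ on each end,
with $Y_e$ geometric. The coefficients $(\dot F_e,\dot z_e)$ of $Y_e$, the weighted
$C^{2,1/2}$ norms of the $r_e$, and the norm of $u$ on the compact part are at most
$C\|\varphi\|$. The constant is locally uniform in the family.
\end{itemize}

The divergence theorem shows that any surface with exponentially asymptotic
unduloid ends satisfies
\begin{equation}\label{eq:flux}
\sum_eF_e=2\int(1-H)\,\nu .
\end{equation}
The linearization of $2(1-H)$ is $\calL$. So in (F2) we have
$\sum_e\dot F_e=\int\varphi\,\nu$.

\subsection{The gluing theorem}

\begin{theorem}\label{thm:gluing}
Given a network of genus $g$, there is an Alexandrov embedded CMC surface of genus
$g$ whose ends have exactly the forces of the rays.
\end{theorem}

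\begin{proof}
Let $\Lambda$ be a large parameter. Constants $C$ do not depend on $\Lambda$. Denote the
data of the network by $x^0_v$ and $F^0_{ve}$, and the length of the edge $e$ by $l_e$.

\textit{Step 1. Matching the asymptotes.}
For each vertex take a triunduloid $T_v$ from (F1), with translation $x_v$ and with
forces $F_v=(F_{ve})$ near $F_v^0$. The asymptote of its end $e$ has a neck at
$z_{ve}=x_v+\hat z_{ve}(F_v)$, where $\hat z_{ve}$ is smooth. We restrict the forces to the
affine space $\mathcal F$ on which they balance at each vertex, are opposite at the
two ends of each edge, and are the given ones on the rays.

Let $q_e$ be the integer part of $\Lambda l_e/|\tau(F^0_{ve})|$. The two ends belonging to
an edge $e=vv'$ are asymptotic to the same unduloid $D_e$ if
\begin{equation}\label{eq:match}
z_{v'e}-z_{ve}=q_e\,\tau(F_{ve}).
\end{equation}
With $x_v=\Lambda y_v$ this reads
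\[
y_{v'}-y_v=\frac{q_e}{\Lambda}\,\tau(F_{ve})
+\frac{1}{\Lambda}\bigl(\hat z_{ve}(F_v)-\hat z_{v'e}(F_{v'})\bigr).
\]
The unknowns are $F\in\mathcal F$ and $y$ modulo translation. Since
$\dim\mathcal F=3g$, there are as many unknowns as equations. In the limit
$\Lambda\to\infty$ the given network is a solution.

A vector in the kernel of the linearization at this solution satisfies
$\dot y_{v'}-\dot y_v=K_e\dot F_{ve}$, where $K_e$ is a positive multiple of $d\tau$. Summing
over the edges gives
\[
\sum_e\ip{K_e\dot F_{ve}}{\dot F_{ve}}
=-\sum_v\Bigl\langle\dot y_v,\sum_{e\text{ at }v}\dot F_{ve}\Bigr\rangle=0 .
\]
So $\dot F=0$ and $\dot y$ is a translation. By the implicit function
theorem,~\eqref{eq:match} has a solution $(y,F)=(x^0,F^0)+O(1/\Lambda)$, at which the
linearization of the rescaled system has uniformly bounded inverse. We fix this
solution. The length of the vector~\eqref{eq:match} is $\Lambda_e=\Lambda l_e+O(1)$.

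\textit{Step 2. The approximate surface.}
Along $e=vv'$, both $T_v$ and $T_{v'}$ are normal graphs over $D_e$. We interpolate
between them where $|t-\Lambda_e/2|\le1$, and discard the rest of the two ends. This
gives an immersion $f$ of a surface $\Sigma$ of genus $g$, with uniformly bounded
geometry. Joining the solids bounded by the $T_v$ in the same way shows that
$\Sigma$ bounds a properly immersed three-manifold.

There is $\kappa>0$ such that $H-1=O(e^{-\kappa\Lambda})$. Moreover, on the middle part
$|t-\Lambda_e/2|\le\Lambda_e/4+1$ of each edge, the Jacobi operators of $\Sigma$, $T_v$, $T_{v'}$
and $D_e$ differ by $O(e^{-\kappa\Lambda})$.

Fix $\delta\in(0,\kappa/3)$ such that $\delta$ and all $\delta/l_e$ are less than $\gamma$. On $\Sigma$ we
use H\"older norms with weight $e^{\delta t}$ on the rays and no weight elsewhere. Let
$\xi_i$ be a cutoff function supported on the $i$th ray and equal to one far out.
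Let $\xi_0\ge0$ be a bump function on the compact part of one triunduloid $T_{v_0}$,
such that $\int\xi_0\,\nu\otimes\nu$ is invertible. For $u\in C^{2,1/2}$ and
$b_i,\lambda\in\R^3$ put
\[
\calH(u,b,\lambda)=2-2H\Bigl(f+u\nu+\sum\xi_ib_i\Bigr)-\xi_0\ip{\lambda}{\nu}.
\]
This map into $C^{0,1/2}$ has uniformly bounded second derivative near $0$. Its
derivative at $0$ is
\[
(u,b,\lambda)\mapsto\calL U-\xi_0\ip{\lambda}{\nu},\qquad U=u+\sum\xi_i\ip{b_i}{\nu}.
\]

\textit{Step 3. The linear problem.}
We show that this derivative has a right inverse of norm at most $Ce^{\delta\Lambda}$. All
choices below are made linearly in $\varphi$.

Let $\|\varphi\|\le1$. Cutting at the middle of each edge, write $\varphi=\sum\varphi_v$ and regard
$\varphi_v$ as a function on $T_v$. Add $\xi_0\ip{\lambda}{\nu}$ to $\varphi_{v_0}$, with $\lambda=O(\Lambda)$
chosen so that
\begin{equation}\label{eq:total}
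\sum_v\int_{T_v}\varphi_v\,\nu=0 .
\end{equation}
Apply (F2) on $T_v$, with rate $\delta$ on rays and $\delta/l_e$ on edges. Then
$\|\varphi_v\|\le Ce^{\delta\Lambda/2}$, and we obtain solutions $u_v$, equal to $Y_{ve}+r_{ve}$ on the
ends.

We now add Jacobi fields from (F1) to the $u_v$, so that $Y_{ve}=Y_{v'e}$ on each $D_e$
and $Y_{ve}$ is a translation field on each ray. First, the coefficients $\dot F_{ve}$ at
$v$ can be changed to any triple with sum $\int\varphi_v\nu$. By~\eqref{eq:total} and the
connectedness of the graph, we can make them zero on the rays and opposite on each
edge. What remains is the linearization of~\eqref{eq:match} with an inhomogeneous
term, and this is solvable by Step~1. The added fields have coefficients at most
$C\Lambda^2e^{\delta\Lambda/2}$. Write $Y_e$ for the common field on $D_e$.

Define $U=u_v$ on the compact part and the rays of $T_v$. On the edge $e=vv'$ define
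\[
U=Y_e+\xi_{ve}r_{ve}+\xi_{v'e}r_{v'e},
\]
where $\xi_{ve}$ decreases from one to zero between the distances $3\Lambda_e/4$ and
$3\Lambda_e/4+1$ from $v$. On the $i$th ray, $U=\ip{b_i}{\nu}+O(e^{-\delta t})$ for some $b_i$. So
$U$ comes from a pair $(u,b)$, and $(u,b,\lambda)$ has norm at most $Ce^{\delta\Lambda}$.

The error $\calL U-\xi_0\ip{\lambda}{\nu}-\varphi$ is supported on the middle parts of the
edges. The differences between the operators contribute $O(e^{(\delta-\kappa)\Lambda})$. The
cutoffs contribute
\[
O\bigl(e^{\delta\Lambda/2}e^{-3\delta\Lambda/4}\bigr)
+O\bigl(\Lambda^2e^{\delta\Lambda/2}e^{-3\gamma\Lambda_e/4}\bigr).
\]
All these terms tend to zero, since $\gamma l_e>\delta$. A Neumann series gives the right
inverse.

\textit{Step 4. The nonlinear problem.}
We have $\|\calH(0)\|\le Ce^{-\kappa\Lambda}$ and $2\delta<\kappa$. For large $\Lambda$ the contraction
principle gives a zero $(u,b,\lambda)$ of $\calH$ with norm $O(e^{(\delta-\kappa)\Lambda})$. The
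perturbed surface is uniformly $C^2$-close to $\Sigma$. So its ends are embedded and it
bounds a properly immersed three-manifold.

Its ends are asymptotic to translates of the asymptotes of $\Sigma$. Hence they have
the forces of the rays, and these sum to zero. If $\nu'$ is the perturbed normal,
then~\eqref{eq:flux} gives $\int\xi_0\ip{\lambda}{\nu}\,\nu'=0$. This forces $\lambda=0$, so the
surface has mean curvature one.
\end{proof}

\subsection{The range of necksizes}
We conclude by combining the two parts.

\begin{theorem}\label{thm:main2}
For each $g\ge1$, the set of triples of necksizes of Alexandrov embedded CMC
surfaces of genus $g$ with three ends is $\calP$. A three-ended Alexandrov embedded CMC
surface whose necksizes are not in $\calP$ is a triunduloid. This is the case if one
of its ends is cylindrical, if equality holds in one of the
inequalities~\eqref{eq:spherical}, or if $\sum\arccos(1-n_i/\pi)\ge\pi$.
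\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main1}, the necksizes of a surface of positive genus lie in
$\calP$. By Proposition~\ref{prop:network} and Theorem~\ref{thm:gluing}, every triple
in $\calP$ occurs in genus $g$. The last statement follows from~\eqref{eq:chi} and the
remark after it.
\end{proof}

\end{document}
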